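# Proof of the Square-Root Magnetization Law in the S=1 Antiferromagnetic Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $S=1$ Heisenberg antiferromagnetic chain begins to magnetize exactly at the singlet–triplet gap $\Delta$, with magnetization per site asymptotic to $\sqrt{2\Delta(h-\Delta)}/\pi v$. For every fixed number of magnons, the low-lying levels of a long ring converge to those of impenetrable bosons. Nothing is assumed about the magnons. Their band, finite mass and repulsion are all derived, starting from the recently proved Haldane gap.

---

The $S=1$ chain $H=\sum_{j=1}^L \mathbf S_j\cdot\mathbf S_{j+1}$, on a ring of even length, has a singlet ground state and a gap. A weak field term $-hQ$, with $Q=\sum_jS_j^z$, therefore leaves it unmagnetized. Tsvelik [1], using fermions, and Affleck [2], using repelling bosons, predicted that the magnetization per site appears at the triplet gap $\Delta$ and follows the Pokrovsky–Talapov law [3]

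$$m(h)\simeq \frac{\sqrt{2\Delta(h-\Delta)}}{\pi v}.\tag{1}$$

Here $v$ is defined by the magnon dispersion $\Delta+v^2k^2/2\Delta$. Sørensen and Affleck [4] supported Eq. (1) numerically with up to three magnons on up to 100 sites. Later numerical work measured the scattering length and the next correction [5]. For continuum bosons with a given repulsive potential, the corresponding energy expansion is a theorem [6].

For the spin chain, the argument for Eq. (1) rests on three assumptions:

- There is a single magnon band with a quadratic minimum.
- Parallel magnons have neither bound states nor a zero-energy resonance.
- Few-magnon energies determine the energy at nonzero density.

Rigorous work on quasiparticles in gapped chains also assumes an isolated band [7]. The gap itself became a theorem, with computer assistance, only this year [8]. We show here that all three assumptions hold. We write $O(L^{-\infty})$ for a quantity smaller than every power of $1/L$, and call such a quantity *negligible*.

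**Theorem.** *Let $\mathcal E_M$ be the lowest energy with $Q=M$. There are constants $\Delta>0$ and $0<v<\infty$ for which the following hold as $L\to\infty$.*

*(a) For small $k$, the lowest level with $Q=1$ on which translation by two sites acts as $e^{2ik}$ is $\mathcal E_0+\Delta+v^2k^2/2\Delta+O(k^4)+O(L^{-\infty})$.*

*(b) Fix $M\ge1$. Any fixed number of the lowest levels with $Q=M$ are, with multiplicity, the lowest of*

$$\mathcal E_0+M\Delta+\frac{v^2}{2\Delta}\Big(\frac{2\pi}{L}\Big)^2\sum_{i=1}^M n_i^2+o(L^{-2}).\tag{2}$$

*Here $n_1<\dots<n_M$ are integers for odd $M$ and half-odd integers for even $M$. In particular,*

$$\mathcal E_M-\mathcal E_0=M\Delta+\frac{(\pi v)^2(M^3-M)}{6\Delta L^2}+o(L^{-2}).$$

*(c) Let $m(h)$ be any limit point of $Q/L$ in ground states of $H-hQ$. Then $m(h)=0$ for $0\le h<\Delta$, and the ratio of the two sides of Eq. (1) tends to $1$ as $h\downarrow\Delta$.*

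We use three recent results.

**(G)** For large even $L$ the ground state is unique, with a gap of at least some $\gamma>0$ [8]. The infinite chain has exactly one translation-invariant ground state. That state is pure, and local expectation values on the ring converge to it with error $O(\sqrt L e^{-c\sqrt L})$ [9, Theorems 2.1 and 2.2].

**(P)** Suppose a partition function has the form $Z(L,\beta)=\operatorname{tr}X_\beta^L$ for even $L$, with $X_\beta$ Hermitian. Suppose also that $Z(2L,\beta)/Z(L,\beta)^2$ and $Z(2L,2\beta)/Z(2L,\beta)^2$ are at least $0.99$ for one pair $(L,\beta)$. Then all larger even rings have a unique ground state and a uniform gap [8; 10, Sec. II].

**(Y)** A spin-½ Heisenberg antiferromagnet on a bipartite graph, in a staggered field $b>0$, has a unique ground state and a gap of at least a universal constant times $b$ [11].

We first prove convexity in $M$ and pass to a frame in which the ground state is a product. We then treat one magnon, two magnons and $M$ magnons in turn. The decisive step is Lemma 6, which excludes a resonance. Constants $c,C>0$ may change from line to line.

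Rotate the odd sites by $\pi$ about the $z$ axis. The bond energy becomes $-S^xS^x-S^yS^y+S^zS^z$, whose off-diagonal elements are nonpositive. By the Perron–Frobenius theorem, each sector $Q=M$ has a unique positive, translation-invariant ground state $\psi_M$.

**Lemma 1.** *Let $A$ be one of*

$$\sum_j\xi_jS^z_j\quad(\xi_j\text{ real}),\qquad -(S^z_0)^2,\qquad Y=S_0^xS_1^x+S_0^yS_1^y+S_0^zS_1^z .$$

*For $s,\tau\ge0$, let $\lambda_M$ be the norm of $e^{-\tau H/2}e^{sA}e^{-\tau H/2}$ in the sector $Q=M$. Then $\lambda_{M-1}\lambda_{M+1}\le\lambda_M^2$. In particular, $\mathcal E_M$ is convex in $M$.*

*Proof.* We use stable polynomials, as has been done for exclusion processes and spin Hamiltonians [12]. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane.

Write each spin as a symmetric pair of spins ½, and represent a set $B$ of up spins by $\prod_{a\in B}z_a$. For $t\ge0$ and $|\zeta|\le1$, the gate $\exp[t(s^xs^x+s^ys^y-\zeta s^zs^z)]$ maps $(z_1+w_1)(z_2+w_2)$ to a positive multiple of

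$$z_1z_2+w_1w_2+b(z_1w_2+z_2w_1)+c(z_1w_1+z_2w_2),\qquad b\pm c=e^{t(\zeta\pm1)/2}.$$

The eigenvalues of this form are proportional to $1+b+c$, $1-b-c$, $b-c-1$ and $c-b-1$. Only the first is positive. A quadratic form with nonnegative coefficients and one positive eigenvalue is stable, and an operator whose image of this product is stable preserves stability [13].

The operator $e^{\xi s^z}$ only rescales a variable. On symmetric states, the gate with $\zeta=1$ between the two halves of one spin is a multiple of $e^{-t(S^z)^2}$. By the Trotter formula, $T=e^{sA}e^{-\tau H}$ therefore preserves stability.

Apply $T^n$ to $\prod_a(z_a+y)$ and set every $z_a=1$. The result is $\sum_My^{L-M}\langle 1_M|T^n|1_M\rangle$, where $1_M$ is the uniform vector in sector $M$. This polynomial has only real zeros, so its coefficients are log-concave. Take $n$-th roots and let $n\to\infty$. ∎

Group the sites into $N=L/2$ cells of two, and let $|0\rangle$ be the Néel state. In the $S^z$ basis, call a cell *excited* if it differs from its Néel value. Let $\mathcal N_X$ count the excited cells in an arc $X$, and let $\mathcal N$ count all of them.

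**Lemma 2.** *There is a unitary $U$, commuting with $Q$ and with cell translations, such that $U|0\rangle=\psi_0$ and*

$$\tilde H:=U^\dagger(H-\mathcal E_0)U=\sum_{|X|\le N/3}k_X+O(N^{-\infty}),\qquad \tilde H\ge c\,\mathcal N.\tag{3}$$

*The Hermitian terms $k_X$ act on arcs $X$, do not depend on $N$, are translation covariant and conserve $Q$. They annihilate the unexcited state of $X$, and $\|k_X\|=O(|X|^{-\infty})$.*

*Proof.* We first show that $H-b\sum_j(-1)^jS^z_j$ is uniformly gapped for $b\ge0$. In the unrotated frame, expand its partition function in the bond terms $\sum_\alpha(iS_j^\alpha)(iS^\alpha_{j+1})$, as in [9, Sec. 3.1], keeping the field in the single-site evolution. Each site contributes a kernel $T_{\pm b}$ that is symmetric in the histories of its two bonds. Time reversal fixes $iS^\alpha$ and reverses $b$. Hence $T_{-b}=T_b^\dagger$ and $Z=\operatorname{tr}(T_bT_b^\dagger)^{L/2}$, as (P) requires.

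At $b=0$ and $\beta=L^2$, (G) shows that both ratios in (P) tend to $1$. Fix a large $L$. By continuity the ratios stay above $0.99$ for $b\le b_0$, with some $b_0>0$. For $b\ge b_0$, apply (Y) to the $2L$ spins ½. Their ground state is symmetric on each site, by Perron–Frobenius.

Thus $(1-s)H-s\sum_j(-1)^jS_j^z$, $0\le s\le1$, is a uniformly gapped path. Let $U$ be its spectral flow [14]. It has the stated symmetries. It maps local operators to sums of local terms with rapidly decaying norms, which agree with their infinite-chain limits up to negligible errors.

From each resulting term on $X$, subtract its expectation in $|0\rangle$. Subtract also the operators $|\phi_I\rangle\langle0_I|$, $I\subset X$, and their adjoints, where $\phi_I$ is the component that the term creates from $|0\rangle$ with excitations spanning exactly $I$. For each $I$ these operators sum to zero, because $|0\rangle$ is an eigenvector. What remains is $k_X$. Note that $\pm k_X\le\|k_X\|\mathcal N_X$.

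Let $c_N$ be the best constant in $\tilde H\ge c_N\mathcal N$. For every $\nu>0$ there is a $\Lambda$ such that $\mathcal N\le\nu N+\Lambda\tilde H$ for large $N$. Otherwise, averaging over cell translations would give a limit state of minimal energy density with a positive density of excited cells. Its average with its one-site translate is a translation-invariant ground state [15], which contradicts the uniqueness and purity in (G).

Both $\mathcal N$ and $\tilde H$ annihilate $|0\rangle$, so $\mathcal N\le(\nu N/\gamma+\Lambda)\tilde H$. Hence $Nc_N\to\infty$.

Now cut the ring into two nearly equal arcs, close each into a ring, and average over the position of the cuts, in the manner of Knabe [16]. The altered terms are bounded on average by $C\mathcal N/N$, so

$$c_N\ge\min(c_{\lfloor N/2\rfloor},c_{\lceil N/2\rceil})-C/N.$$

Iterate this down to sizes between $N_0$ and $2N_0$. The total loss is $O(1/N_0)$, so $c_N$ is bounded below once $N_0$ is chosen large. ∎

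We work in this product frame unless stated otherwise. The sum $\sum_Xk_X$ also defines $\tilde H$ on the infinite line, acting on configurations with finitely many excited cells. Operator inequalities on rings pass to the line by testing them on finitely supported vectors.

We will often use the IMS localization formula [17]. For real functions $\chi=(\chi_\alpha)$ of the configuration,

$$\sum_\alpha\chi_\alpha\tilde H\chi_\alpha=\tfrac12\{|\chi|^2,\tilde H\}+\mathcal R,\qquad \pm\mathcal R\le2\sum_X\|k_X\|\,\delta_X^2\,\mathcal N_X.\tag{4}$$

Here $\mathcal R=-\frac12\sum_\alpha[\chi_\alpha,[\chi_\alpha,\tilde H]]$. The number $\delta_X$ bounds the change of $\chi$ between configurations that agree outside $X$ and are both excited in $X$. It may depend on the configuration outside $X$.

Put $W_M(N)=\mathcal E_M-\mathcal E_0$. Let $w(\rho)$ be the usual thermodynamic limit of $W_M(N)/N$ as $M/N\to\rho$. It is convex by Lemma 1.

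**Lemma 3.** *For large $N$ and $1\le M\le cN$,*

$$|W_M(N)-Nw(M/N)|\le CM^2/N^2.\tag{5}$$

*Moreover, $W_1(N)$ converges to the bottom $\Delta$ of the $Q=1$ spectrum of $\tilde H$ on the line.*

*Proof.* A product trial state gives $W_M\le CM$. Hence $\langle\mathcal N\rangle\le CM$ in the ground state, by Eq. (3).

Consider the ground state with charge $2M$ on $2N$ cells. Put $d=N/(AM)\ge1$, with $A$ a large constant. Let $D_x$ be the distance from $\{x,x+N\}$ to the excited cells, and define

$$a_x=\min\{1,(D_x/d-1)_+\},\qquad a_*=N^{-1/2}\Big(N-\sum_xa_x^2\Big)_+,\qquad\chi=a/|a|.$$

We have $|a|^2\ge3N/4$. A change inside $X$ alters at most $C(d+|X|)$ of the $a_x$, each by at most $\min(1,|X|/d)$. Hence $\delta_X^2\le C|X|^2/(dN)$, and the error in Eq. (4) is at most $CAM^2/N^2$.

Where $\chi_*\ne0$ we have $\mathcal N\ge AM/10$. For large $A$, this component has higher energy than any we need to consider.

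Where $\chi_x\neq0$, no cell within $d$ of $x$ or $x+N$ is excited. We may cut there and close the two halves into rings, at a cost $O(d^{-\infty})$. By convexity, the two rings together have energy at least $2W_M(N)$. Thus

$$W_{2M}(2N)\ge2W_M(N)-CM^2/N^2.$$

Iterating gives $Nw(M/N)\ge W_M(N)-CM^2/N^2$.

The same construction with one cut, on $N$ cells, yields a state of charge $M$ that is unexcited within $d$ of the cut and has energy at most $W_M(N)+CM^2/N^2$. Placing copies of it side by side proves the other half of Eq. (5). For $M=1$ this state also gives $\Delta\le\liminf W_1(N)$. Finitely supported trial vectors give $\limsup W_1(N)\le\Delta$. ∎

Define $K=\tilde H-\Delta Q$. Convexity gives $W_M\ge|M|W_1$. On the line, therefore,

$$K\ge0,\qquad K\ge\gamma\ \text{ on vectors with }Q\le0\text{ that are orthogonal to }|0\rangle.\tag{6}$$

**Lemma 4.** *Fix $M\geq1$ and $f\in C_c^\infty(\mathbb R)$, and work in the sector $Q=M$.*

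*(i) For every $n$, $\|\mathcal N^nf(K)\|$ is bounded uniformly in $N$, and on the line.*

*(ii) Let the arcs $I_1,\dots,I_j$ have mutual distances at least $r$ and lengths at most a power of $r$. On vectors excited only in these arcs,*

$$f(K)=f(K^{(1)}+\dots+K^{(j)})+O(r^{-\infty}).$$

*Here $K^{(i)}$ is the line operator acting on the $i$-th cluster. To the same accuracy, the result is excited only within $r/3$ of the arcs.*

*Proof.* Apply Eq. (4) with $\chi=\mathcal N^{n/2}$, truncated at a large value if necessary, and use $K\ge c\mathcal N-\Delta M$. This gives

$$c\langle u,\mathcal N^{n+1}u\rangle\le\operatorname{Re}\langle u,\mathcal N^nKu\rangle+C\langle u,\mathcal N^nu\rangle.$$

If $u=f(K)u'$, then $Ku$ has the same form. So (i) follows by induction.

For (ii), write $f(K)$ as a Fourier integral of $e^{-itK}$. Times $|t|>r^{1/2}$ and terms $k_X$ longer than $r^{1/4}$ contribute $O(r^{-\infty})$. Write the vector as $B|0\rangle$, with $B$ supported in the arcs. The Lieb–Robinson bound [14] lets us evolve $B$ using only the terms within $r/3$ of the arcs, and this evolution factorizes. ∎

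We turn to a single magnon. Call a run of unexcited cells between consecutive excited cells a *void*. The *diameter* of a configuration is the length of the shortest arc containing its excitations.

**Lemma 5.** *For $Q=1$, the spectrum of $K$ near zero is a single smooth band*

$$\epsilon(p)=p^2/2\mu+O(p^4),\qquad 0<\mu<\infty,$$

*where $p$ is the cell momentum. The low levels on a ring agree with it up to negligible errors.*

*Proof.* Let $f$ be supported below $\gamma$. A configuration of diameter $s$ with $\mathcal N\le\sqrt s$ splits into two nonempty clusters at distance at least $c\sqrt s$. One of them has $Q\le0$. Let $P_{x,s}$ project on configurations spanning $[x,x+s]$. Equation (6) and Lemma 4 give

$$\|P_{x',s'}f(K)P_{x,s}\|=O\big((1+s+s'+|x-x'|)^{-\infty}\big).$$

So at momentum $p$ the operator $f(K)$ is compact and smooth in $p$, and its range consists of rapidly decaying vectors. The same argument on a ring shows that $f(K)$ there is the periodization of the line operator, up to a negligible error. The levels below $\gamma/2$ are thus discrete, and they agree on ring and line.

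Let $\epsilon(p)$ be the lowest level at momentum $p$, capped at $\gamma/4$. It is continuous, and it is even because $H$ is real. Perron–Frobenius gives $\epsilon(0)=0$, so $W_1(N)=\Delta+O(N^{-\infty})$.

Return to the frame of Lemma 1, and put $K'=H-\mathcal E_1\ge0$ in the sector $Q=1$. If $u=|u|e^{i\vartheta}$ has momentum $p$, then $|u|e^{in\vartheta}$ has momentum $np$. The off-diagonal elements of $K'$ are nonpositive, and $1-\cos nt\le n^2(1-\cos t)$. Hence

$$\epsilon(np)\le n^2\epsilon(p).\tag{7}$$

We claim that zero is an eigenvalue only at $p=0$, and is simple there. By Eq. (7), a zero at irrational $p/2\pi$ would force $\epsilon\equiv0$. So if the claim fails, there is a $q$ with the following property: for $N$ divisible by $q$, two real orthonormal states of period $q$ have negligible $K'$ energy.

Choose a real unit vector $u=u_+-u_-$ in their span whose positive and negative parts have equal norms. Since $\langle u_+,K'u_-\rangle\le0$, both $u_\pm$ have negligible energy. In the product frame they therefore equal $N^{-1/2}\sum_{x\in q\mathbb Z_N}C^\pm_x|0\rangle$, up to negligible errors. Here the $C_x^\pm$ are translates of rapidly decaying operators of charge $1$, taken from a fixed finite-dimensional space. Pass to a subsequence on which these operators converge.

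Let $B$ be strictly local and conserve $Q$, in the frame of Lemma 1. Nearest-neighbor exchanges connect all configurations of an interval that have the same charge. So the entries of $B$ are bounded in modulus by those of $C_B(CN-K')^n$, for some fixed $n$. As $\langle u_+,u_-\rangle=0$ and $K'u_-$ is negligible, $\langle u_+,Bu_-\rangle$ is negligible.

On the other hand, there are strictly local operators $O_\pm$ of charge $1$ with

$$a_\pm=\lim\sqrt N\langle u_\pm,O_\pm\psi_0\rangle\ne0.$$

They are obtained by truncating $UC_0^\pm U^\dagger$. Take $B=O_+O_{-,y}^\dagger$, where $O_{-,y}$ is $O_-$ translated by $y\in q\mathbb Z$. Expand $N\langle u_+,Bu_-\rangle$ in connected correlations of the product state $|0\rangle$. There are three contributions:

- One pairing tends to $a_+\bar a_-$.
- The other pairing allowed by charge is proportional to $N\langle u_+,u_-\rangle=0$.
- The connected four-point functions sum to $O(y^{-\infty})$.

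For large fixed $y$ the total is nonzero, a contradiction. This proves the claim.

The lowest band is therefore simple and smooth near $0$, and positive elsewhere. Choosing $n$ in Eq. (7) with $\pi/2\le n|p|\le\pi$ gives $\epsilon(p)\ge cp^2$. ∎

This proves part (a), with $p=2k$ and $v^2=4\Delta/\mu$. It also shows that $K\ge-O(N^{-\infty})$ on rings.

Next we introduce magnon wave functions. Choose $\eta>0$ small, and a smooth cutoff $\theta(p)$ that equals $1$ where $\epsilon\le\eta$ and is supported where the band is isolated. Redefine $\epsilon$ outside that support so that it is smooth, even and at least $\eta$ there. Let $w_x$ be the rapidly decaying Fourier transform of $\theta(p)$ times a smooth normalized band eigenvector.

Fix $M\ge2$, and put $R=\lfloor N^{1/1000}\rfloor$ and $r=R^{1/3}$. Define

$$J\phi=\sum\phi(x_1,\dots,x_M)\,w_{x_1}\otimes\dots\otimes w_{x_M}.$$

The sum runs over $M$-point subsets of the ring with all spacings at least $r/2$, and each $w_x$ is truncated at radius $r/10$. The map $J$ is uniformly bounded. For spacings at least $r$ we have, up to negligible errors,

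$$KJ=J\sum_i\epsilon(p_i),\qquad J^\dagger J=\prod_i\theta(p_i)^2.\tag{8}$$

Let $\mathcal C$ be the space of $M$-point subsets of the circle of length $1$. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\nabla^2$ on $\mathcal C$ with Dirichlet conditions at contact. The eigenfunctions are Slater determinants times a sign function, and the eigenvalues are $(2\pi)^2\sum n_i^2$, with $n_i$ as in Eq. (2) [18].

Use the trial states $JF(\cdot/N)$, with $F$ smooth and vanishing near contact. By min–max, the $\ell$-th level of $K$ in sector $M$ obeys

$$\limsup 2\mu N^2E_{M,\ell}\le\lambda_\ell.\tag{9}$$

Now let $K\psi=E\psi$ with $E=O(N^{-2})$, and put $\phi=J^\dagger\psi$. Let $P$ project on configurations with at least $M$ voids of length $2r$ or more. Up to negligible errors,

$$\Big(\sum_i\epsilon(p_i)-E\Big)\phi=0\ \text{ for spacings}\ge r,\qquad P\psi=PJ\phi.\tag{10}$$

The first identity follows from Eq. (8). For the second, take $f$ equal to $1$ near zero and supported below $\eta$. Let $u$ consist of $M$ nonempty clusters in given arcs at distances at least $2r$. By Lemma 4(ii) and Eq. (6), $f(K)u$ receives a contribution only when every cluster has charge $1$. Hence $f(K)u=Jf(\sum\epsilon)J^\dagger u$, and

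$$\langle u,\psi\rangle=\langle f(K)u,\psi\rangle=\langle J^\dagger u,f(\textstyle\sum\epsilon)\phi\rangle=\langle J^\dagger u,\phi\rangle.$$

The last step uses the first identity and the smoothness of $(f(s)-1)/(s-E)$. Summing over the polynomially many choices of arcs proves Eq. (10).

We now come to two magnons. Convexity forbids binding, but it still allows a resonance, in which the magnons would behave as free bosons. The next bound is crude, but a resonance would violate it.

**Lemma 6.** *For large $L$, $\kappa:=\mathcal E_2-2\mathcal E_1+\mathcal E_0\ge L^{-30}$.*

*Proof.* Suppose not, and work in the frame of Lemma 1. Write $\langle\cdot\rangle_M$ for expectations in $\psi_M$, and $X''=X_0-2X_1+X_2$ for second differences in $M$. Apply Lemma 1 with $\tau=L^3$ and $\|A\|\le C$, replacing $H$ by $H-\mathcal E_0-W_1Q$.

The variational principle gives $\lambda_0\ge\langle e^{sA}\rangle_0$ and $\lambda_2\ge e^{-\tau\kappa}\langle e^{sA}\rangle_2$. By Lemma 5, the gap within the sector $Q=1$ is at least $c/L^2$. Hence $\lambda_1\le\langle e^{sA}\rangle_1+Ce^{-cL}$ for $s\le1$. It follows that

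$$\big(\log\langle e^{sA}\rangle\big)''\le2L^{-27}.$$

Set $s=L^{-9}$ and expand to second order. We obtain $\langle A\rangle''\le CL^{-9}$. If $\langle A\rangle''=0$, we also obtain $(\operatorname{Var}A)''\le CL^{-9}$.

The operator $Y$ is $2S_0^zS_1^z$ minus the bond energy, whose second difference is $\kappa/L$. So the choices $A=Y$ and $A=-(S_0^z)^2$ give

$$\langle S_0^zS_1^z\rangle''\le CL^{-9},\qquad\langle(S_0^z)^2\rangle''\ge-CL^{-9}.\tag{11}$$

For $A=\sum_j\xi_jS_j^z$, the expectation $\langle A\rangle_M=(M/L)\sum_j\xi_j$ is linear in $M$. Since $\|A\|^2\le L\sum_j\xi_j^2$, the quadratic form

$$\Gamma(\xi)=-(\operatorname{Var}A)''+CL^{-8}\sum_j\xi_j^2$$

is positive semidefinite. It is also translation invariant.

Let $e_j$ be the unit vectors. By Eq. (11), $\Gamma(e_0-e_1)\le CL^{-8}$. The triangle inequality for $\sqrt\Gamma$ then gives $\Gamma(e_0-e_j)\le CL^{-6}$ for all $j$. Since $Q$ does not fluctuate, $\Gamma(L^{-1}\sum_je_j)\le CL^{-9}$. Averaging over $j$ yields $\Gamma(e_0)\le CL^{-6}$.

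By the Cauchy–Schwarz inequality, the associated bilinear form obeys $\Gamma(e_0,e_1)\le CL^{-6}$. But

$$\Gamma(e_0,e_1)=(M^2/L^2)''-\langle S_0^zS_1^z\rangle''\ge2L^{-2}-CL^{-9},$$

a contradiction. ∎

We sharpen this bound by comparing two ring sizes, in the spirit of Lüscher's finite-volume method [19]. Let $s$ denote the separation of the two magnons.

**Lemma 7.** *The two-magnon ground state has $K$ energy $(1+o(1))\pi^2/\mu N^2$. Up to a negligible error, a multiple of it is*

$$\Psi=\Psi_c+J(\varphi\,1_{R/10\le s\le N-R/10}),\qquad \varphi(s)=\cos p(s-N/2),\quad pN=\pi+o(1).\tag{12}$$

*The vector $\Psi_c$ is supported on diameters at most $R/5$. The part of $\Psi$ with diameter at most $R$ has norm $O(N^{-2/5})$.*

*Proof.* Normalize the ground state by $\|\psi\|^2=N$. Its energy $E$ is positive by Lemma 6. Define $p>0$ by $2\epsilon(p)=E$. Equation (9) gives $pN\le\pi+o(1)$.

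The function $\phi=J^\dagger\psi$ depends only on $s$ and is symmetric under $s\to N-s$. The ratio $(2\epsilon(p')-E)/(\cos p-\cos p')$ is smooth and positive in $p'$, uniformly in $N$, so its inverse has a rapidly decaying kernel. Equation (10) therefore gives, for $2r\le s\le N-2r$ and up to negligible errors,

$$\phi(s+1)+\phi(s-1)=2\cos p\;\phi(s).$$

Thus $\phi=A\varphi$ in this range, with $|A|\le CN^{-1/2}$.

A configuration with diameter above $R/5$ and $\mathcal N\le\sqrt R$ has two voids longer than $2r$. By Eq. (10) and Lemma 4(i),

$$\psi=\psi_c+J(\phi\,1_{R/10\le s\le N-R/10})$$

up to a negligible error, with $\psi_c$ translation invariant and supported on diameters at most $R/5$.

Put $a=A\cos(pN/2)$. Then $|\phi(s)-a|\le CRN^{-3/2}$ for $2r\le s\le R$. On a ring of only $R$ cells, define

$$V=\psi_c+aJ(1_{R/10\le s\le R-R/10}),$$

giving $\psi_c$ the same local amplitudes as before.

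On diameters at most $R/3$, the vector $KV$ can be computed from $K\psi=E\psi$, with an error coming from $\phi-a$. On larger diameters it is negligible, because $\epsilon(0)=0$. Therefore $\|KV\|\le CR^3N^{-3/2}$.

Lemma 6 on the small ring gives $K\ge R^{-31}$, so $\|V\|\le CR^{34}N^{-3/2}$. Testing $V$ against well-separated pairs bounds $|a|$, and subtraction then bounds $\psi_c$:

$$|a|+N^{-1/2}\|\psi_c\|\le CR^{35}N^{-3/2}.$$

The normalization of $\psi$ now forces $|A|\ge cN^{-1/2}$. Hence $\cos(pN/2)=O(R^{35}/N)$, which gives $pN=\pi+o(1)$. Take $\Psi=\psi/A$. ∎

For more magnons we must first exclude larger clusters. Let $D_j$ be the least length such that $j$ arcs of that length cover the excited cells, and put $D_0=\infty$. Let $\mathbb P$ denote probability over configurations.

**Lemma 8.** *In a normalized eigenstate $\psi$ with $Q=M$ and $K$ energy $O(N^{-2})$, we have $\mathbb P(D_{M-1}\le t)\to0$ whenever $t=o(N)$.*

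*Proof.* We first show that, for large $t$,

$$K\ge c/t^2\quad\text{on vectors of charge }2\le q\le M\text{ and diameter at most }t.\tag{13}$$

Decompose by momentum $p$, and let $e(p')$ be the line energy of the same internal wave function at momentum $p'$. We may assume $e(p)\le1$, so that $\langle\mathcal N\rangle\le C$. Then $e\ge0$ and $|e''|\le C$, which imply

$$e(p')\le2e(p)+C(p'-p)^2.$$

Given $\delta>0$, Dirichlet's approximation theorem supplies a ring size $N'\in[3t,3t/\delta]$ and a momentum $p'\in2\pi\mathbb Z/N'$ with $|p'-p|\le2\pi\delta/N'$. The wave function fits on that ring. Lemma 7 and convexity give $e(p')\ge c/N'^2$. Choosing $\delta$ small proves Eq. (13).

We now prove $\mathbb P(D_j\le t)\to0$ by induction on $j\le M-1$. By the pigeonhole principle we may enlarge $t$, with $\sqrt N\le t=o(N)$, so that $\mathbb P(t/2\le D_j\le3t)\to0$. Let $g$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Put

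$$\chi=g(D_j/t)\,[1-g(D_{j-1}/10t)].$$

Apply Eq. (4). Up to negligible errors, its remainder involves only configurations with $t/2\le D_j\le3t$ or $D_{j-1}\le30t$, and these have vanishing probability. With Lemma 4(i) we get $\langle\chi\psi,K\chi\psi\rangle=o(t^{-2})$.

On the support of $\chi$ there are $j$ clusters of diameter at most $2t$, at distances at least $6t$. Up to a negligible error, $K$ acts there as a sum over clusters. Since $j<M$, some cluster has charge at most $0$ or between $2$ and $M$. Equations (6) and (13) give

$$\langle\chi\psi,K\chi\psi\rangle\ge ct^{-2}\|\chi\psi\|^2-O(N^{-\infty}).$$

Thus $\|\chi\psi\|\to0$, which completes the induction. ∎

We can now prove part (b). Take such an eigenstate and put $\Phi_N(y)=N^{M/2}\phi(Ny)$. Along a subsequence, $2\mu N^2E\to\lambda$ and $\Phi_N\to\Phi$ weakly in $L^2(\mathcal C)$.

Localize the first identity of Eq. (10) with a smooth cutoff and use $\epsilon(p)\ge cp^2$. This gives a discrete $H^1$ bound away from contact, so the convergence is strong there.

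Let $\chi_\delta$ be a smooth cutoff that equals $1$ for spacings above $\delta N/2$ and vanishes for spacings below $\delta N/4$. On configurations with $D_{M-1}>\delta N$, Eq. (10) and Lemma 4(i) give $\psi=J(\chi_\delta\phi)$ up to a negligible error. On the remaining configurations, $\psi$ is small by Lemma 8. There $J(\chi_\delta\phi)$ is also small, because it involves only spacings between $\delta N/4$ and $2\delta N$.

So $\|\psi-J(\chi_\delta\phi)\|\to0$ when $N\to\infty$ and then $\delta\to0$. By Eq. (8), orthonormal eigenstates have orthonormal limits $\Phi$.

It remains to identify the boundary condition. Equation (10) gives

$$\langle(-\nabla^2-\lambda)F,\Phi\rangle=0\tag{14}$$

for smooth $F$ vanishing near contact. We show that Eq. (14) also holds for

$$F=\sin(\pi s)\,g_0(s)\,g(y_1,y_3,\dots,y_M),\qquad s=y_2-y_1\ge0.\tag{15}$$

Here $g_0$ is a smooth cutoff equal to $1$ near $0$, and the smooth function $g$ keeps all other spacings bounded below.

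Build a test vector $T$ by placing the state (12) on the pair and the states $w_{x_3},\dots,w_{x_M}$ on the other magnons. Multiply the $J$ part of the pair by $g_0g$. Multiply $\Psi_c$ by $g$, evaluated at its leftmost excited cell.

Where the pair has diameter at most $R/3$, use the eigenvalue equation for $\Psi$. The function $g$ varies by $O(R/N)$ across the pair, and all energies are $O(N^{-2})$. By Lemma 7, this part of $(K-E)T$ has norm at most

$$CR^2N^{-1}N^{-2/5}N^{(M-2)/2}=o(N^{M/2-2}).$$

Elsewhere Eq. (8) applies, and $\varphi(Ns)\to\sin\pi s$ together with its derivatives. Altogether,

$$(K-E)T=\frac1{2\mu N^2}J\big[((-\nabla^2-\lambda)F)(\cdot/N)\big]+o(N^{M/2-2}).$$

Taking the inner product with $\psi$ proves Eq. (14) for the functions (15).

Now let $F$ be any Dirichlet eigenfunction. It vanishes to second order where two contacts coincide. Removing a $\delta$-neighborhood of those edges with a smooth cutoff therefore changes $\nabla^2F$ by $O(\delta)$ in $L^2$.

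Near a single contact, use a partition of unity and subtract a function of the form (15) with the same normal derivative. The remainder is $O(s^2)$. Cutting it off at $s\sim\delta$ changes its Laplacian by $O(\sqrt\delta)$ in $L^2$. Hence Eq. (14) holds for every Dirichlet eigenfunction.

By completeness, $\lambda$ is a Dirichlet eigenvalue and $\Phi$ is a corresponding eigenfunction. Since orthonormality is preserved, $\liminf2\mu N^2E_{M,\ell}\ge\lambda_\ell$. Together with Eq. (9) and $\mu N^2=\Delta L^2/v^2$, this proves part (b); the case $M=1$ is Lemma 5. It also shows that the magnon wave functions take the form proposed in Refs. [2,4].

Finally we pass to nonzero density. Fix $M$ and let $N\to\infty$ in Eq. (5). With $\rho=M/N$, part (b) gives

$$\frac{w(\rho)-\Delta\rho}{\rho^3}=\frac{\pi^2}{6\mu}+O(1/M)+o(1).$$

The numerator is increasing in $\rho$, and consecutive values of $M/N$ have ratio tending to $1$. The estimate therefore holds for all $\rho\downarrow0$, and we may then let $M\to\infty$. The energy per site, $e(m)=w(2m)/2$, obeys

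$$e(m)=\Delta m+\frac{(\pi v)^2}{6\Delta}m^3+o(m^3).\tag{16}$$

Because $e$ is convex, its one-sided derivatives equal $\Delta+(1+o(1))(\pi vm)^2/2\Delta$. Every limit point $m(h)$ minimizes $e(m)-hm$, which gives Eq. (1). For $0\le h<\Delta$, the bound $W_M\ge|M|W_1$ gives $m(h)=0$. This proves part (c). ∎

To summarize, the critical field of the $S=1$ Heisenberg chain equals its singlet–triplet gap, its dilute magnons are impenetrable bosons, and Eq. (1) holds with the predicted coefficient. The only computer-assisted input is the gap theorem of Ref. [8], used through (G). The argument treats rings, and it gives neither the numerical values of $\Delta$ and $v$ nor the scattering-length correction to Eq. (16).
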